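\documentclass{article}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Lap}{\mathcal{L}}

\begin{document}

\title{\textsc{Green Functions and Upper Bounds for the}\\
\textsc{Intersection of Projective Torsion Points}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
\small
\textbf{Abstract.} Two elliptic curves from the family used by Bogomolov and Fu share at most $86$ projective torsion points, unless their branch loci coincide. The best known example has $34$. This follows from the bound $85$, proved here, for every torsion packet on every complex curve of genus $2$. For arbitrary pairs of elliptic curves we obtain the bound $137$, with finitely many exceptions.

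\textbf{Keywords.} Elliptic curve $\cdot$ Torsion packet $\cdot$ Arakelov--Green function $\cdot$ Unlikely intersection

\textbf{Mathematics Subject Classification.} 14H52 $\cdot$ 14G40
\end{quote}

\section{Introduction}

We work over $\CC$, which covers all fields of characteristic $0$. The torsion subgroup of an elliptic curve $(E,O)$ is written $E[\infty]$. A \emph{pair} consists of two triples $(E_i,O_i,\pi_i)$, where $\pi_i:E_i\to\PP^1$ is even of degree $2$ and $\pi_1(E_1[2])\neq\pi_2(E_2[2])$. Pairs are taken up to isomorphism and a common automorphism of $\PP^1$. We put
\[
I=\pi_1(E_1[\infty])\cap\pi_2(E_2[\infty]),
\]
and write $V_i\subset\mathrm{Aut}(\PP^1)$ for the Klein four-group induced by the translations by $E_i[2]$.

The set $I$ is finite \cite{BT}. Bogomolov and Fu \cite{BF1} constructed a pair with $\#I\geq14$, later raised to $22$ \cite{BF2}, and conjectured that $\#I$ is bounded. Fu and Stoll \cite{FS} found infinitely many pairs with $\#I\geq22$, and one with $\#I=34$. All these examples lie in the family
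\[
E_\delta:y^2=x^4-(\delta^2+\delta^{-2})x^2+1,\qquad O_\delta=(\delta,0),\qquad\pi_\delta=x.
\]
The pairs from this family are exactly those with $V_1=V_2$, and it is suggested in \cite{FS} that the maximum of $\#I$ occurs among them.

Boundedness is due to DeMarco, Krieger and Ye \cite{DKY} when there are three common branch points. The general case follows from \cite{Ku,GGK}, and was also proved by Poineau \cite{Po}. These proofs give no numerical bound. The explicit bounds of \cite{BBH} depend on primes of suitable reduction. Those of Yu, Yuan and Zhou for torsion points on curves (see \cite{Yu}) are uniform but very large. The examples suggest the following.

\begin{question}\label{q}
Is $\#I\leq34$ for every pair, and $\#I\leq22$ for all but finitely many pairs?
\end{question}

We do not settle this question, but we prove upper bounds of comparable size. The main result, theorem \ref{main}, gives
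\[
34\leq\max_{V_1=V_2}\#I\leq86.
\]
It rests on theorem \ref{packet}, which says that a torsion packet on any curve of genus $2$ has at most $85$ points. Theorem \ref{general} makes no assumption on $V_1$ and $V_2$. It gives $\#I\leq137$ for all but finitely many pairs, $\#I\leq50$ for all but finitely many nonisogenous pairs, and $\#I\leq22$ for every pair that cannot be defined over $\Qb$.

These theorems are proved in section \ref{s4}. The global argument for theorem \ref{packet} is the one used over function fields by Looper, Silverman and Wilms \cite{LSW}. The new ingredient is the archimedean estimate of section \ref{s2}, and the finite places are treated in the appendix. Section \ref{s3} prepares theorem \ref{general} by a B\'ezout count in a jet space, a method that goes back to Buium \cite{Bu} (see also \cite{Bi}).

\section{Green Functions in Genus Two}\label{s2}

Let $C$ be a compact Riemann surface of genus $2$, with hyperelliptic involution $\iota$ and set of Weierstrass points $W$. Let $\omega_1,\omega_2$ be holomorphic forms, orthonormal for $\frac i2\int\omega\wedge\bar\omega'$. We give $C$ the metric $\frac12(|\omega_1|^2+|\omega_2|^2)$, whose area form $\mu$ has mass $1$. Define the double cover $\xi=(\xi_1,\xi_2,\xi_3):C\to S^2$ by
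\[
\tfrac i2\omega_1\wedge\bar\omega_1=(1+\xi_3)\mu,\quad
\tfrac i2\omega_2\wedge\bar\omega_2=(1-\xi_3)\mu,\quad
\tfrac i2\omega_2\wedge\bar\omega_1=(\xi_1+i\xi_2)\mu.
\]
It is the function $x=\omega_2/\omega_1$ followed by stereographic projection, and $\int\xi_j\mu=0$. Let $\gamma$ be half the pullback of the uniform probability measure on $S^2$. The metric equals $\frac12(1+|x|^2)|\omega_1|^2$, so its Gaussian curvature $\kappa$ satisfies
\begin{equation}\label{curv}
\kappa\mu=-4\pi\gamma.
\end{equation}

Write $\Lap f=\frac1{2\pi}(\Delta f)\mu$ and $\langle f_1,f_2\rangle=\frac1{2\pi}\int(\nabla f_1\cdot\nabla f_2)\mu$. The Green function $g$ is the symmetric kernel with $\Lap g(\cdot,Q)=\mu-\delta_Q$ and $\int g(\cdot,Q)\mu=0$. Put
\[
h(P)=\int g(P,\cdot)\gamma,\qquad\En=\int h\gamma,\qquad
\varrho(P)=\lim_{Q\to P}\bigl(g(P,Q)+\log\mathrm{dist}(P,Q)\bigr).
\]
Then $\Lap h=\mu-\gamma$, $\int h\mu=0$ and $\En=\langle h,h\rangle\geq0$. Multiplying our metric by $e^{-2\varrho}$ gives the Arakelov metric, whose curvature form is $-4\pi\mu$ \cite{La}. Hence $\Lap\varrho=2(\gamma-\mu)$, and we can define a constant $c$ by
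\begin{equation}\label{robin}
\varrho=c-\tfrac12\log\pi-\tfrac34-2h.
\end{equation}

The Zhang--Kawazumi invariant \cite[Proposition 2.5.3]{Z2} is twice the sum of the $g$-energies of the four forms $\frac i2\omega_m\wedge\bar\omega_n$. That is,
\[
\varphi=4\iint g(P,Q)\,\bigl(\xi(P)\cdot\xi(Q)\bigr)\,\mu(P)\mu(Q).
\]
We use the following identity of de Jong, which is the equality $\chi=\varphi$ proposed in \cite{J2} and established in \cite{J3}:
\begin{equation}\label{dejong}
\sum_{w'\in W\setminus\{w\}}g(w,w')=-\log2-\frac\varphi4\qquad\text{for each }w\in W.
\end{equation}

The Green function of the sphere pulls back to
\[
G(P,Q)=-\log\frac{|\xi(P)-\xi(Q)|}2-\frac12,
\]
which satisfies $\Lap G(\cdot,Q)=2\gamma-\delta_Q-\delta_{\iota Q}$ and $\int G(\cdot,Q)\gamma=0$. Comparing Laplacians and integrals against $\gamma$, we get
\begin{equation}\label{sphere}
g(P,Q)+g(P,\iota Q)=G(P,Q)+2h(P)+2h(Q)-2\En.
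\end{equation}

Wilms \cite{Wi} proved that $\varphi>\frac12$. We need a version with a remainder term.

\begin{prop}\label{phi}
$\varphi\geq\frac12+4\En$.
\end{prop}

\begin{proof}
Let $s=\xi(P)\cdot\xi(Q)$. The measures $\xi_j\mu$ are $\iota$-invariant and have mass $0$, so \eqref{sphere} gives
\[
4\En=\iint2G\,\mu\mu,\qquad\varphi=\iint2sG\,\mu\mu.
\]
In terms of the Legendre polynomials $p_l$, we have
\[
2G=-1-\log\frac{1-s}2=\sum_{l\geq1}\frac{2l+1}{l(l+1)}p_l(s).
\]
The recurrence $(2l+1)sp_l=(l+1)p_{l+1}+lp_{l-1}$ turns this into
\[
2sG=\frac12+\frac13p_1(s)+\sum_{l\geq2}\frac{2l+1}{l(l+1)-2}p_l(s).
\]
The numbers $m_l=\iint p_l(s)\mu\mu$ are nonnegative by the addition theorem, and $m_1=0$. Both series can be integrated term by term. Indeed, their Abel means converge in $L^3(S^2\times S^2)$, the density of $\xi_*\mu$ lies in $L^{3/2}$, and the integrated terms are nonnegative. The result follows by comparing the coefficients of $m_l$.
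\end{proof}

\begin{prop}\label{const}
$\displaystyle c\leq-\sum_{w\in W}h(w)+4\En-\frac\varphi4+\frac14-\frac12\log2$.
\end{prop}

\begin{proof}
Write $C$ as $y^2=f(x)$ with $\omega_1=dx/y$. Then $\mu/\gamma$ is a constant multiple of $(1+|x|^2)^3/|f(x)|$, so
\[
\log\frac\mu\gamma=\sum_{w\in W}G(\cdot,w)+\lambda
\]
for a constant $\lambda$. Integration against $\gamma$ and Jensen's inequality give $\lambda\leq0$.

As $Q\to P\notin W$, the ratio of $\frac12|\xi(P)-\xi(Q)|$ to $\mathrm{dist}(P,Q)$ tends to $(2\pi\gamma/\mu)^{1/2}$. So \eqref{sphere} gives
\[
\varrho(P)+g(P,\iota P)=\frac12\sum_wG(P,w)+\frac{\lambda-1-\log2\pi}2+4h(P)-2\En.
\]
By \eqref{sphere} again, $\frac12G(P,w)=g(P,w)-h(P)-h(w)+\En$. Substituting this and \eqref{robin}, we find that $h(P)$ cancels:
\[
g(P,\iota P)-\sum_wg(P,w)=-c-\sum_wh(w)+4\En+\frac14-\frac12\log2+\frac\lambda2.
\]
Now let $P$ tend to $w_0\in W$. Then $g(P,\iota P)-g(P,w_0)\to-\log2$, so the left side tends to $\varphi/4$ by \eqref{dejong}.
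\end{proof}

The next estimate takes the place of Elkies' lower bound for Green sums \cite{La}. It adapts the smearing argument of Lieb and Narnhofer \cite{LN} (see \cite{BL} for spheres). The error caused by the curvature is absorbed by another term, so no injectivity radius appears.

\begin{prop}\label{smear}
For distinct points $P_1,\ldots,P_N\in C$ and any real $t\geq1$,
\[
\sum_{i\neq j}g(P_i,P_j)+2(t-1)\sum_ih(P_i)+t^2\En\geq-N\Bigl(c+\frac12\log(N+t)\Bigr),
\]
where the first sum is over ordered pairs.
\end{prop}

\begin{proof}
Define $R>0$ by $\pi R^2(N+t)=1$. For $0<s\leq R$ put
\[
\chi(s)=\log\frac Rs-\frac12+\frac{s^2}{2R^2},\qquad k(s)=\chi'(s)^2+\frac{4\chi(s)}{R^2},
\]
and extend both by $0$ for $s>R$. They are nonnegative, and $\chi(R)=\chi'(R)=0$. We claim that
\begin{equation}\label{calc}
\int_\varepsilon^Rk(s)s\,ds=\log\frac R\varepsilon-\frac14+o(1)\quad(\varepsilon\to0),
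\qquad\int_r^\infty(s-r)k(s)\,ds\leq\chi(r)\quad(r>0).
\end{equation}
The first statement is a direct integration. For the second, scale to $R=1$ and take $r\leq1$. Then $\chi''-k=5-3s^2+4\log s$, and the right side minus the left side is $\Phi(r)=\int_r^1(s-r)(\chi''-k)\,ds$. We have $\Phi(1)=0$ and $\Phi'(r)=r(1-r^2+4\log r)\leq0$, so $\Phi\geq0$.

Let $r$ now denote the distance to $\{P_1,\ldots,P_N\}$, and set
\[
U=\sum_ig(\cdot,P_i),\qquad\Psi=\chi(r),\qquad
S=\sum_{i\neq j}g(P_i,P_j)+\sum_i\varrho(P_i).
\]
The logarithmic singularities of $U$ and $\Psi$ cancel, and $U-\Psi$ is Lipschitz. A subscript $\varepsilon$ will mean integration over $\{r>\varepsilon\}$. Since $\Lap U=N\mu$ there and $\int U\mu=0$, Green's formula gives
\[
\langle U,U\rangle_\varepsilon=S-N\log\varepsilon+o(1),\qquad
\langle U,\Psi\rangle_\varepsilon=N\Bigl(\log\frac R\varepsilon-\frac12\Bigr)-N\int\Psi\mu+o(1).
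\]
Also $|\nabla r|=1$ almost everywhere, and $2(N+t)=\frac1{2\pi}\cdot\frac4{R^2}$. Therefore
\begin{equation}\label{green}
\langle U-\Psi,U-\Psi\rangle+2t\int\Psi\mu
=S-N(2\log R-1)+N\log\varepsilon+\frac1{2\pi}\int_{r>\varepsilon}k(r)\mu+o(1).
\end{equation}

Outside a null set, each point of $C$ is joined to $\{P_1,\ldots,P_N\}$ by a unique shortest geodesic. This divides $C$ into $N$ regions, each star-shaped in geodesic polar coordinates $(s,\vartheta)$ about its point $P_i$, with $r=s$. In these coordinates $\mu=J\,ds\,d\vartheta$, and the Jacobi equation reads
\[
J(s)=s+\int_0^s(s-u)\,|\kappa|J(u)\,du.
\]
Multiply by $k(s)$, integrate, and exchange the order of integration. By \eqref{curv} and \eqref{calc},
\begin{align*}
\frac1{2\pi}\int_{r>\varepsilon}k(r)\mu
&\leq N\int_\varepsilon^Rk(s)s\,ds+\frac1{2\pi}\int_C\Bigl(\int_r^\infty(s-r)k(s)\,ds\Bigr)|\kappa|\mu\\
&\leq N\Bigl(\log\frac R\varepsilon-\frac14\Bigr)+2\int\Psi\gamma+o(1).
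\end{align*}
So the left side of \eqref{green} is at most $S-N(\log R-\frac34)+2\int\Psi\gamma$.

Finally,
\[
\langle U-\Psi,h\rangle=\int(U-\Psi)(\gamma-\mu)=\sum_ih(P_i)-\int\Psi\gamma+\int\Psi\mu.
\]
Expanding $0\leq\langle U-\Psi+th,U-\Psi+th\rangle$ thus yields
\[
0\leq S-N\Bigl(\log R-\frac34\Bigr)+2t\sum_ih(P_i)+t^2\En-2(t-1)\int\Psi\gamma.
\]
The last term can be dropped because $t\geq1$. It remains to insert \eqref{robin} and the value of $R$.
\end{proof}

We apply proposition \ref{smear} twice. Applied to the Weierstrass points, it bounds $c$. Applied to arbitrary points, it then gives the estimate we want.

\begin{thm}\label{local}
Any $86$ distinct points of $C$ satisfy
\[
\sum_{i\neq j}g(P_i,P_j)>-\frac{86\cdot85}{20}\,\varphi.
\]
\end{thm}

\begin{proof}
Write $\varphi=\frac12+\eta$, so that $0\leq\En\leq\eta/4$ by proposition \ref{phi}. Proposition \ref{smear} for the set $W$ with $t=22$, together with \eqref{dejong}, gives
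\[
-6\log2-\tfrac32\varphi+42\sum_wh(w)+484\En\geq-6c-3\log28.
\]
Bounding $\sum_wh(w)$ from above by proposition \ref{const}, we obtain
\[
36c\leq652\En-12\varphi+\tfrac{21}2+3\log\tfrac7{128}\leq151\eta+\tfrac92+3\log\tfrac7{128}.
\]
Since $\log\frac7{128}<-2.906$, it follows that $c<4.2\eta-0.117$. Now take $N=86$ and $t=1$ in proposition \ref{smear}. As $\frac12\log87<2.233$,
\[
\frac1{86}\sum_{i\neq j}g(P_i,P_j)>-2.116-4.2\eta-\frac\eta{344}>-2.125-4.25\eta=-\frac{85}{20}\varphi.\qedhere
\]
\end{proof}

\section{Differential Equations for Torsion Points}\label{s3}

Consider a nonconstant family of pairs over an irreducible curve $B$. We shrink $B$ and pass to finite covers as needed. Let $K$ be an algebraic closure of $\CC(B)$, let $t\in\CC(B)$ be nonconstant, and let $\partial=d/dt$. In this section $\omega_i$ is a nonzero invariant differential on $E_i$.

The curve $X=\{\pi_1=\pi_2\}\subset E_1\times E_2$ is integral, and $X\cdot X=8$. It has a node over each common branch point and is smooth elsewhere. Its normalization $\tilde X$ has genus at least $2$, and $\omega_1,\omega_2$ have no common zero on $\tilde X$. The action of $\Gamma=\{\pm1\}^2$ on $\tilde X$ determines the pair up to the choice of origins. As $\mathrm{Aut}(\tilde X)$ is finite, $\tilde X$ is not isotrivial.

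For $P\in E_i(K)$ put $z_i(P)=\int_{O_i}^P\omega_i$. Choose a monic operator $M_i\in K[\partial]$ of order $2$ that kills the periods of $\omega_i$. Then $P\mapsto M_iz_i(P)$ is a homomorphism $E_i(K)\to K$ \cite{Ma}, so it kills torsion. Let $L_i$ be either $M_i$ or $(\partial-b_i)M_i$ with $b_i\in K$. Let $n_i$ be its order, and put $n=n_1+n_2$. We call $(P_1,P_2)\in X(K)$ a \emph{solution} if $L_1z_1(P_1)=L_2z_2(P_2)=0$.

We first put these equations in algebraic form. Let $u$ be an \'etale coordinate on an affine open subset of $E_i$, with $\omega_i=\psi\,du$. Let $f\mapsto f^\partial$ be the derivation extending $\partial$ with $u^\partial=0$, and put $w_i=\psi(P)\,\partial(u(P))$. Then $\partial(f(P))=(df/\omega_i)(P)\,w_i+f^\partial(P)$, and for suitable primitives
\begin{equation}\label{jets}
\partial z_i=w_i+\int\psi^\partial du,\qquad
\partial^2z_i=\partial w_i+\frac{\psi^\partial}\psi w_i+\int\psi^{\partial\partial}du.
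\end{equation}
In $M_iz_i$ the integrals combine to an algebraic function, so $M_iz_i=\partial w_i+\alpha w_i+\beta$ with $\alpha,\beta$ regular. A change of the coordinate $u$ adds a regular function to $w_i$.

We obtain an affine bundle $\mathcal J\to E_1\times E_2$ of rank $n-2$. Its fibre coordinates are $w_1,w_2$, together with $w_i'$, standing for $\partial w_i$, when $n_i=3$. The formulas above and the equations $L_iz_i=0$ define a derivation $D$ of $\mathcal O_{\mathcal J}$, which extends $\partial$ and commutes with $\Gamma$. Give $w_i$ weight $1$ and $w_i'$ weight $2$. Then $D$ raises weights by at most $1$, and $D^{n_i-1}w_i$ has weight at most $n_i-1$.

For a local equation $\theta$ of $X$, put $\theta_j=D^j\theta$, which has weight at most $j$. Let $Y_k\subset\mathcal J$ be the subscheme $\theta_0=\cdots=\theta_k=0$. Each solution lifts canonically to a point lying on every $Y_k$. The next proof uses a Gauss map argument in the spirit of Pillay and Ziegler \cite{PZ}.

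\begin{prop}\label{chain}
Let $Z$ be an irreducible component of $Y_k$ that dominates $X$, and let $m$ be its multiplicity. Then one of $\theta_{k+1},\ldots,\theta_{k+m}$ does not vanish identically on $Z$.
\end{prop}

\begin{proof}
Suppose otherwise. In the local ring of $\mathcal J$ along $Z$, the $m+1$ nested ideals of $Y_k,\ldots,Y_{k+m}$ have colengths between $1$ and $m$. So two consecutive ones coincide. This ideal is stable under $D$, and in characteristic $0$ so is its radical. After spreading out over $B$, the vector field $D$ is therefore tangent to $Z$.

Fix a general value $t_0$ and a small smooth open set $\Omega\subset Z_{t_0}$. For $t$ near $t_0$, the flow of $D$ followed by the projection gives a nonconstant holomorphic map $e_t:\Omega\to X_t$. Along the flow, $z_i$ satisfies the linear equation $L_iz_i=0$. Hence $z_i\circ e_t$ is a linear combination of the initial values $\partial^jz_i$, $j<n_i$, with coefficients depending only on $t$. By \eqref{jets}, these initial values have rational differentials. So $e_t^*\omega_1$ and $e_t^*\omega_2$ are rational forms on $Z_{t_0}$.

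The functions on $X_t$ whose pullback by $e_t$ is rational form a subfield of $\CC(X_t)$. It contains the nonconstant function $s=\omega_2/\omega_1$, and also $ds/\omega_1$. Thus $\omega_1$ and $\omega_2$ descend to the smooth projective curve $X_t'$ with this function field. It follows that $X_t'$ has genus at least $2$. The map $\tilde X_t\to X_t'$ is unramified, since $\omega_1,\omega_2$ have no common zero.

By the theorem of de Franchis and Severi, the fixed variety $Z_{t_0}$ dominates only finitely many curves of genus at least $2$. This leaves finitely many possibilities for $\tilde X_t$, although $\tilde X$ is not isotrivial.
\end{proof}

For $n=4$, the following count is an analogue of Salmon's count of flecnodes.

\begin{thm}\label{bezout}
For $n=4,5,6$, the solutions lie over at most $22$, $50$, $137$ points of $\PP^1$, respectively.
\end{thm}

\begin{proof}
We may assume $n_1\geq n_2$. We first show that over the generic point of $X$, the scheme $Y_k$ has codimension $k$ in $Y_0$ for $k\leq n-2$. By proposition \ref{chain} with $m=1$, it is enough to check that $Y_k$ is reduced there for $k\leq n-3$.

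Let $p_i$ and $p_{ij}$ be the first and second derivatives of $\theta$ along the vector fields dual to $\omega_1,\omega_2$. Then $p_1p_2\neq0$ on $X$. The equation $\theta_1=p_1w_1+p_2w_2+\cdots$ can be solved for $w_1$. For $n\geq5$, the equation $\theta_2=p_1w_1'+\cdots$ can be solved for $w_1'$. This settles $n=4,5$.

For $n=6$, the terms of $\theta_3$ involving the $w_j'$ are $3\sum p_{ij}w_iw_j'$ and a linear form in $w_1',w_2'$. The generic fibre of $Y_2$ is a plane, parametrized by
\[
(w_1,w_2)=a\,(p_2,-p_1)+\text{constant},\qquad
(w_1',w_2')=b\,(p_2,-p_1)+\text{polynomial in }a.
\]
On this plane $\theta_3=(3qa+q_0)b+(\text{polynomial in }a)$, where $q=p_{11}p_2^2-2p_{12}p_1p_2+p_{22}p_1^2$. Here $q\neq0$, because the tangent direction of $X$ is not constant. A polynomial of degree $1$ in $b$ with squarefree leading coefficient is squarefree, so $Y_3$ is reduced.

Next compactify the fibres of $Y_0=\mathcal J|_X$ to weighted projective spaces. This gives a projective variety $\bar Y_0$ of dimension $n-1$. Let $H$ be the divisor at infinity, and let $F$ be the pullback of $\mathcal O(X)|_X$. The divisor $2H$ is Cartier and ample on the fibres, and so is $H$ if $n=4$.

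Transition functions change each fibre coordinate only by terms of lower weight. So $H$ is the product of $X$ and a weighted projective space, and $\mathcal O(2H)|_H$ is the pullback of $\mathcal O(2)$. Hence $H$ and $F$ are nef, with $H^{n-1}=0$, $F^2=0$ and $H^{n-2}F=8\cdot2^{4-n}$. Therefore
\[
\nu=\prod_{j=1}^{n-1}(jH+F)=2^{7-n}(n-1)!\sum_{j=1}^{n-1}\frac1j
\]
equals $88$, $200$, $548$ for $n=4,5,6$. We show that each $x\in\PP^1$ below a solution accounts for at least $4$ of $\nu$.

Let $Z_k$ be the closure in $\bar Y_0$ of the part of the cycle $[Y_k]$ that dominates $X$. For $1\leq k\leq n-2$, the function $\theta_k$ defines a section of $kH+F$ on the support of $Z_{k-1}$. (Square it to get a section of a line bundle.) It cuts out $Z_k+R_k$, where $R_k$ is effective and each of its components lies in $H$ or in a fibre over $X$. Thus
\begin{equation}\label{total}
\nu=Z_{n-2}\cdot\bigl((n-1)H+F\bigr)+\sum_{k=1}^{n-2}R_k\cdot\prod_{j=k+1}^{n-1}(jH+F),
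\end{equation}
and every component makes a nonnegative contribution. The lifted solutions over $x$ form one $\Gamma$-orbit, so there are two cases.

(A) \emph{They do not lie on $Z_{n-2}$.} Then each lies on a component of some $R_k$ that is contained in a fibre and not in $H$. Such a component contributes at least $3$ if $n=4$, and at least $\prod_{j=k+1}^{n-1}(j/2)\geq2$ if $n\geq5$. Unless $x$ is a common branch point, $X$ has at least two points over $x$, and we get at least $4$.

If $x$ is a common branch point, then $p_1=p_2=0$ at the node. So $\theta_1$ is constant on the fibre over the node, and vanishes there because it vanishes at the solution. This whole fibre lies in $R_1$ and contributes at least $(n-1)!\,2^{4-n}\geq6$.

(B) \emph{They lie on the curve $Z_{n-2}$.} For a component $Z$ of multiplicity $m$, let $j$ be the least index with $\theta_j|_Z\neq0$. By proposition \ref{chain}, $j\leq n-2+m\leq m(n-1)$. So $\theta_j$ has at most $mZ\cdot((n-1)H+F)$ zeros on the normalization of $Z$. The first term of \eqref{total} therefore bounds the total number of these zeros, counted with multiplicity.

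Near the points over $x$, take $\theta=\pi_1-\pi_2$ in an affine coordinate that is finite at $x$. Then all $\theta_j$ are $\Gamma$-invariant. The stabilizer in $\Gamma$ of a point of the normalization acts faithfully on its component, because that component dominates $X$. So the order of the stabilizer divides the order of vanishing at the point. An orbit of zeros over $x$ thus has total multiplicity at least $4$.

Different points $x$ use different fibres, so their number is at most $\nu/4$.
\end{proof}

\section{Intersection of Projective Torsion Points}\label{s4}

A \emph{torsion packet} on a curve is a maximal set of points whose differences are torsion in the Jacobian.

\begin{thm}\label{packet}
Every torsion packet on a smooth projective complex curve of genus $2$ has at most $85$ points.
\end{thm}

\begin{proof}
Suppose that $P_1,\ldots,P_{86}\in C$ are distinct and have torsion differences. By specialization we may assume that $C$ and the $P_i$ are defined over a number field, over which $C$ has semistable reduction. Let $v$ run over the complex embeddings, with $n_v=1$, and over the finite places, with $n_v$ the logarithm of the size of the residue field.

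We use Zhang's admissible pairing and admissible dualizing sheaf $\omega$. Facts (A) and (B) below are from \cite{Z1}, and (C) is \cite[Corollary 1.3.3]{Z2}.

(A) For $P\neq Q$ we have $(P,Q)=\sum_vn_v\bigl(i_v(P,Q)+g_v(P,Q)\bigr)$. At a complex embedding, $i_v=0$ and $g_v$ is the function of section \ref{s2}. At a finite place, $i_v\geq0$ and $g_v$ is the admissible Green function of the reduction graph.

(B) We have $(P,P)=-(P,\omega)$. The self-intersection of a divisor of degree $0$ is a negative multiple of its N\'eron--Tate height.

(C) In genus $2$ we have $(\omega,\omega)=\frac25\sum_vn_v\varphi_v$.

Applying (B) to $2P_i-\omega$ gives $(P_i,\omega)\geq\frac18(\omega,\omega)$. Applying it to the torsion class $P_i-P_j$, with $i\neq j$, gives
\[
(P_i,P_j)=-\tfrac12(P_i+P_j,\omega)\leq-\tfrac18(\omega,\omega)=-\tfrac1{20}\sum_vn_v\varphi_v.
\]
Summing over $i\neq j$ and using (A), we get
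\[
\sum_vn_v\Bigl(\sum_{i\neq j}g_v(P_i,P_j)+\frac{86\cdot85}{20}\varphi_v\Bigr)\leq0.
\]
The terms at the complex embeddings are positive by theorem \ref{local}. The terms at the finite places are nonnegative by proposition \ref{graph}, because $\frac{85}{20}>3$. This is a contradiction.
\end{proof}

The main result now follows through the correspondence between pairs and bielliptic curves in \cite{DKY,FS}, which we recall in the proof.

\begin{thm}\label{main}
\textup{(A)} If $\pi_1$ and $\pi_2$ have exactly three common branch points, then $\#I\leq23$.\\
\textup{(B)} If $V_1=V_2$, then $\#I\leq86$. Equivalently, whenever $\delta_1^4,\delta_2^4\neq0,1$ and $\delta_1\neq\pm\delta_2^{\pm1}$,
\[
\#\,\pi_{\delta_1}(E_{\delta_1}[\infty])\cap\pi_{\delta_2}(E_{\delta_2}[\infty])\leq86.
\]
\end{thm}

\begin{proof}
(A) Move the two other branch points to $\infty$ and $0$. Then $E_1:y^2=f(x)$ and $E_2:y^2=xf(x)$ for a separable cubic $f$ with $f(0)\neq0$. The curve $C:y^2=f(u^2)$ has genus $2$. The maps $(u,y)\mapsto(u^2,y)$ and $(u,y)\mapsto(u^2,uy)$ send Weierstrass points to $2$-torsion points, and they induce an isogeny from the Jacobian of $C$ to $E_1\times E_2$.

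So the preimage of $I$ under $u^2:C\to\PP^1$ lies in the torsion packet of the Weierstrass points. The fibres of this map have four points, except for five fibres with two points. Theorem \ref{packet} gives $4\#I-10\leq85$, so $\#I\leq23$.

(B) Let $\beta:\PP^1\to\PP^1$ be the quotient by $V_1=V_2$. It has degree $4$ and three branch points, each with two preimages. We have $\beta\circ\pi_i=\pi_i'\circ[2]$, where $\pi_i'$ is even of degree $2$. The branch points of $\pi_i'$ are those of $\beta$ together with $\beta(\pi_i(O_i))$. These last two points differ, since $\pi_i(E_i[2])$ is the orbit of $\pi_i(O_i)$.

So (A) applies to the set $I'$ of the pair $(\pi_1',\pi_2')$. As $I=\beta^{-1}(I')$, we get $\#I=4\#I'-6\leq86$.
\end{proof}

For arbitrary pairs we use the relative Manin--Mumford theorem of Gao and Habegger \cite[Theorem 1.1]{GH}, in the following case. Suppose that a section of an abelian scheme of relative dimension $r$, over a smooth irreducible quasi-projective variety $T$, has Zariski dense multiples and is torsion on a Zariski dense subset of $T$. Then $r\leq\dim T$.

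\begin{thm}\label{general}
\textup{(A)} All but finitely many pairs satisfy $\#I\leq137$.\\
\textup{(B)} All but finitely many pairs with $E_1$ not isogenous to $E_2$ satisfy $\#I\leq50$.\\
\textup{(C)} Every pair that cannot be defined over $\Qb$ satisfies $\#I\leq22$.
\end{thm}

\begin{proof}
Order the branch points of each $\pi_i$, starting with $\pi_i(O_i)$, and move the first three of $\pi_1$ to $\infty,0,1$. Pairs are then parametrized, finite-to-one, by a $5$-dimensional variety $\mathcal M$ defined over $\mathbb Q$.

(A) Suppose that infinitely many pairs have $\#I\geq N$. For each of them, mark a point of $\mathcal M\times(\PP^1)^N$ consisting of the pair and $N$ distinct elements $x_1,\ldots,x_N$ of $I$. Let $T$ be a component of positive dimension of the Zariski closure of the marked points. Replace $T$ by a connected finite \'etale cover of a smooth open subset, so that the following hold. The $x_j$ are everywhere distinct, they lift to sections $P_j$ of $E_1$ and $Q_j$ of $E_2$, and all endomorphisms of the geometric generic fibre of $E_1\times E_2$ are defined over $T$.

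Among these $2N$ sections choose a maximal family $R_1,\ldots,R_r$ such that $(R_1,\ldots,R_r)$ has Zariski dense multiples in the product of the corresponding $r$ elliptic curves. Then $r\leq\dim T$. By maximality, each $P_j$ and $Q_j$ has a nonzero multiple that is a sum of images of the $R_k$ under homomorphisms.

Take a marked point of $T$, and an integer $d>0$ that kills all $R_k$ at this point. The locus $dR_2=\cdots=dR_r=0$ is nonempty and has positive dimension, so it contains an irreducible curve $B$. On $B$, each $P_j$ and $Q_j$ has a nonzero multiple that is the image of $R_1$ under a homomorphism. (Put $R_1=0$ if $r=0$.)

The pair is not constant along $B$. Otherwise some $x_j$ would vary, and $(P_j,Q_j)$ would sweep out a dense subset of a fixed curve $X$. A nonzero multiple of $X$ would then lie in an elliptic curve, which is impossible because $X\cdot X>0$.

Two nonzero homomorphisms between the same elliptic curves act on differentials by factors whose ratio is an algebraic number. Hence the elements $M_1z_1(P_j)$ lie in $\CC m_1$ for a single $m_1\in K$. Put $L_1=(\partial-\partial m_1/m_1)M_1$, or $L_1=M_1$ if these elements all vanish. Define $L_2$ in the same way from the $Q_j$. All $(P_j,Q_j)$ are then solutions with $n\leq6$, and theorem \ref{bezout} gives $N\leq137$.

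(B) If the marked pairs are nonisogenous, then $\mathrm{Hom}(E_1,E_2)=0$ over $T$. So on $B$ either all $P_j$ or all $Q_j$ are torsion. Thus $n\leq5$ and $N\leq50$.

(C) Let $N=\#I$, and let $T$ be the Zariski closure over $\Qb$ of the single marked point. Then all $P_j$ and $Q_j$ are torsion sections, and the image of $T$ in $\mathcal M$ has positive dimension. Apply theorem \ref{bezout} with $n=4$ to a curve in $T$ whose image in $\mathcal M$ is not a point.
\end{proof}

\begin{rem}
By the example of Fu and Stoll, the optimal constants in theorem \ref{packet} and theorem \ref{main}(B) are at least $34$, and the one in theorem \ref{main}(A) is at least $10$. So these three bounds are within a factor $2.6$ of the truth. The optimal constant in theorem \ref{general}(A) is at least $22$. Our proof does not determine the exceptional pairs in that theorem, and question \ref{q} is left open.
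\end{rem}

\section{Appendix: Reduction Graphs}

Consider the reduction graph of a semistable curve of genus $2$ at a finite place. Let $\mu$ be its admissible measure and $g$ its Green function \cite{Z1}. The measure $\mu$ is a probability measure, and the kernel $g$ is positive semidefinite. The energy of $\delta_x-\mu$ is $g(x,x)$, and the energy of $\delta_x-\delta_y$ is the resistance $r(x,y)$.

The invariant $\varphi$ is computed in \cite{J1}. For the theta graph with edge lengths $a_1,a_2,a_3$, put $R=(\sum1/a_i)^{-1}$. Then $12\varphi=\sum a_i-5R$, and $\mu$ is uniform on the $i$-th edge with mass $m_i=\frac12(1-R/a_i)$. In all other cases the cycles are edge-disjoint and $\varphi=\ell_1+\ell_0/12$, where $\ell_0$ is the total length of the cycles and $\ell_1$ that of the bridges.

Bounds of the following kind are proved in \cite{LSW} for every genus.

\begin{prop}\label{graph}
We have $0\leq g(x,x)\leq3\varphi$ for every $x$. Consequently, any $N$ points of the graph, not necessarily distinct, satisfy $\sum_{i\neq j}g(x_i,x_j)\geq-3N\varphi$.
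\end{prop}

\begin{proof}
If the cycles are edge-disjoint, convexity of the energy gives
\[
g(x,x)\leq\sup_yr(x,y)\leq\ell_1+\ell_0/4\leq3\varphi.
\]

On the theta graph, let $x$ divide the first edge in the ratio $s:(1-s)$. The energy of $\delta_x-\mu$ is its energy with both vertices grounded, plus the energy of the charges $\pm(s-\frac12)$ swept to the vertices. So
\[
g(x,x)=a_1(1-m_1)s(1-s)+\frac1{12}\sum a_im_i^2+R\Bigl(s-\frac12\Bigr)^2.
\]
The middle term equals $\varphi/4$, and $a_1(1-m_1)=\frac12(a_1+R)\geq R$. Hence $g(x,x)\leq\varphi/4+(a_1+R)/8$.

From $\sum a_i\geq9R$ we get $R\leq3\varphi$, and from $a_2+a_3\geq4R$ we get $a_1\leq12\varphi+R$. Thus $g(x,x)\leq\frac52\varphi$. The last assertion follows from $\sum_{i,j}g(x_i,x_j)\geq0$.
\end{proof}

\end{document}
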